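\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,tikz}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{pro}[theorem]{Property}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defin}[theorem]{Definition}
\newcommand{\wri}{\operatorname{wr}}
\newcommand{\lk}{\operatorname{lk}}

\begin{document}

\title{Crossing number is not multiplicative}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Drawing an $n$-strand cable along a minimal diagram of a knot $K$ costs at least $n^2c(K)$ crossings, and it has long been expected that no diagram does better. We construct prime knots $K$ that have, for every $n\geq 2$, an $n$-strand cable with crossing number less than $n^2c(K)$. The expected bound likewise fails for every pattern of wrapping number at least two. Furthermore, the asymptotic crossing number of these knots is smaller than their crossing number by an arbitrarily large amount. This disproves a conjecture of Freedman and He.
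\end{abstract}
\maketitle

\section{Introduction}

Schubert \cite{Sch} discovered two laws for bridge number. The first is $b(K\#K')=b(K)+b(K')-1$. The second is that a satellite $S$ of $K$ with wrapping number $n$ has $b(S)\geq n\,b(K)$. Both say that the obvious way of building a knot from simpler ones cannot be improved, and both have served as templates for other invariants defined by minimizing over all pictures of a knot. For Gabai's width the first law fails: Blair and Tomova \cite{BT} found non-trivial knots that attain the lower bound $w(K\#K')\geq\max\{w(K),w(K')\}$ of Scharlemann and Schultens \cite{SchSch}. A form of the second law survives. Zupan \cite{Zu} showed that an $n$-strand cable of $K$ has width $n^2w(K)$, and Guo and Li \cite{GL} proved $w(S)\geq n^2w(K)$ whenever the winding number is $n$.

This paper concerns the second law for crossing number. When a satellite $S$ of wrapping number $n$ is drawn along a minimal diagram of $K$, each crossing of $K$ becomes a grid of $n^2$ crossings. This suggests the inequality
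\begin{equation}\label{eq:law}
c(S)\geq n^2c(K),
\end{equation}
which is recorded as an unproved belief in \cite{HTW}. In their work on the energy of divergence-free fields, Freedman and He \cite{FH} introduced the {\em asymptotic crossing number}
\[
ac(K)=\inf\{c(S)/n^2 : S \text{ is a satellite of $K$ with winding number } n\geq1\}.
\]
They conjectured that
\begin{equation}\label{eq:FH}
ac(K)=c(K),
\end{equation}
see \cite[Problem 1.68]{Kirby}. This is the weaker form of inequality \eqref{eq:law} in which $n$ is the winding number.

The evidence so far has been favorable. Freedman and He bounded $ac(K)$ from below by the genus of $K$. Lackenby \cite{La} proved $c(S)\geq 10^{-13}c(K)$, and Ketchell \cite{Ke} has given a general lower bound that grows with the wrapping number. Kalfagianni and McConkey \cite{KM} proved inequality \eqref{eq:law} for all cables of adequate knots, and so of alternating knots. We show that it is nevertheless false, even for cables.

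\begin{theorem}\label{thm:cable}
For every positive integer $m$ there are infinitely many prime knots $K$ with the following property. For every $n\geq 2$, some $n$-strand cable $S$ of $K$ satisfies
\[
c(S)\ \leq\ n^2c(K)-4m\lfloor n^2/4\rfloor+n-1\ <\ n^2c(K).
\]
\end{theorem}

\begin{cor}\label{cor:FH}
For every positive integer $m$ there are infinitely many prime knots $K$ with $ac(K)\leq c(K)-m$.
\end{cor}

Nor can the inequality be rescued by restricting the pattern.

\begin{theorem}\label{thm:pattern}
For every pattern of wrapping number $n\geq2$ there are a prime knot $K$ and a satellite $S$ of $K$ with that pattern, suitably framed, such that $c(S)<n^2c(K)$.
\end{theorem}

The saving has a simple source. A minimal diagram of $K$ contains an arc that crosses itself twice. This arc has a second, equally efficient position in another part of the diagram, and the two positions cobound an embedded disk. Half of the strands of the cable can follow each position, and the two halves then do not cross each other there.

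The difficulty is to prove that the diagram of $K$ is minimal. We follow the strategy that Blair and Tomova used for width: build into the knot pieces so complicated that every efficient position must respect them, and then examine the configurations that remain. Their pieces are tangles of high distance. Ours are long twist regions, which we show are visible in every minimal diagram. This lets us exchange $K$ for a link. We bound the crossing number of the link using linking numbers, parallel copies and planarity, an approach to link diagrams used by de Mesmay, Schaefer and Sedgwick \cite{MSS}. The growth rate of crossing number under twisting was studied by Baker and Motegi \cite{BM}; here we need its exact value.

Our examples do not decide whether crossing number is additive under connected sum, or whether $c(S)\geq c(K)$ always holds \cite[Problems 1.65 and 1.67]{Kirby}. Also, the length of the twist regions comes from a compactness argument, so we obtain no explicit bound on $c(K)$.

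Section \ref{sec:prelim} fixes notation and states the results that we quote. Section \ref{sec:twist} shows that long twist regions appear in every minimal diagram. We build the knots in Section \ref{sec:construction}, and in Section \ref{sec:properties} we check that Section \ref{sec:twist} applies to them. Their crossing numbers are computed in Section \ref{sec:lower}. In Section \ref{sec:final} we draw the satellites and deduce the results above.

\section{Definitions and Preliminaries}\label{sec:prelim}

Knots and links are oriented and lie in $S^3$, and diagrams lie in $S^2$. We write $|D|$ for the number of crossings of a diagram $D$ and $\wri(D)$ for its writhe. A {\em pattern} is a knot in a solid torus. Its {\em wrapping number} and {\em winding number} are its minimal geometric and its absolute algebraic intersection numbers with a meridian disk. Identifying the solid torus with a neighborhood of $K$, with any framing, gives a {\em satellite} of $K$. For an $n$-strand cable both numbers equal $n$.

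Let $\sigma$ be the two-strand braid with one positive crossing, with its strands oriented in the same direction.

\begin{defin}
A {\em twisting disk} for a link is a disk that meets it transversely in two points of the same sign. The {\em rung} of the disk is an arc in it joining these points. A {\em system} is a finite non-empty union $\Delta=\Delta_1\cup\dots\cup\Delta_k$ of disjoint twisting disks. We put $C_i=\partial\Delta_i$ and $C=\partial \Delta$.

A diagram $D$ {\em displays} $\Delta$ if, after an ambient isotopy, the link projects to $D$ and each $\Delta_i$ is a small vertical disk across the two strands leaving a positive crossing. Different disks must lie at different crossings.
\end{defin}

The rung is unique up to isotopy. Inserting $\sigma^{\pm1}$ at a twisting disk is a well-defined operation supported near the rung, and it leaves $\Delta$ a system for the new link.

Suppose $\Delta$ is a system for a knot $K$, and let $X$ be the exterior of $K\cup C$. Let $K(n_1,\dots,n_k)$ be the result of inserting $\sigma^{2n_i}$ at each $\Delta_i$, and put $K(N)=K(N,\dots,N)$. The exterior of $K(n_1,\dots,n_k)$ is obtained from $X$ by $-1/n_i$ Dehn filling, and the cores of the filling are the circles $C_i$.

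Since each $C_i$ links $K$, the manifold $X$ is irreducible. A non-trivial simple closed curve in the pair of pants $\Delta_i\cap X$ is either {\em meridional} or parallel to $C_i$. Its linking number with $K$ is $\pm1$ or $\pm2$ accordingly. In particular, $\Delta_i\cap X$ is incompressible.

Let $\langle D\rangle$ be the Kauffman bracket and $\delta=-A^2-A^{-2}$. In bracket calculations $\sigma=A+A^{-1}e$, where $e$ is the smoothing that does not respect orientations and $e^2=\delta e$. Let $s(D)$ be the number of circles in the state that takes the $A^{-1}$-smoothing at every crossing.

\begin{lemma}\cite[Chapters 3 and 5]{Li}\label{lem:bracket}
The Laurent polynomial $f=(-A^3)^{-\wri(D)}\langle D\rangle$ is a non-zero link invariant. Its lowest degree is at least $-3\wri(D)-|D|-2s(D)+2$.
\end{lemma}

An irreducible link exterior is cut by its JSJ tori into Seifert fibered pieces and hyperbolic pieces. Any decomposition along incompressible tori into pieces of these two kinds has the same hyperbolic pieces up to isotopy. A hyperbolic piece contains no essential annulus. By the theorems of Mostow--Prasad and Waldhausen, a homeomorphism between hyperbolic pieces is isotopic to an isometry. See \cite{AFW} for these facts.

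\begin{theorem}[Thurston, see {\cite[Chapter E]{BP}}]\label{thm:filling}
Let $Z$ be a compact orientable $3$-manifold whose interior is hyperbolic of finite volume. Fill a fixed collection of its boundary tori, along slopes that tend to infinity on each of them. Then the filled manifolds are eventually hyperbolic, and the cores are geodesics whose lengths tend to zero. The lengths of all other primitive closed geodesics have a uniform positive lower bound.
\end{theorem}

\begin{theorem}[Whitney, see {\cite[Section 4.3]{Di}}]\label{thm:whitney}
Any two embeddings of a $3$-connected graph in $S^2$ differ by a homeomorphism of $S^2$.
\end{theorem}

\section{Long twist regions}\label{sec:twist}

The aim of this section is to find twist regions in an arbitrary minimal diagram. The Kauffman bracket shows that the diagram has some long twist regions. Hyperbolic geometry then identifies them with the ones we started from.

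\begin{defin}
A system $\Delta$ for a knot $K$ is {\em rigid} if
\begin{enumerate}
\item one hyperbolic JSJ piece of $X$ contains all of $\partial X$, and
\item every system with boundary $C$ is carried to $\Delta$ by an ambient isotopy that preserves $K\cup C$.
\end{enumerate}
\end{defin}

Inserting full twists changes $X$ by a homeomorphism that preserves $\Delta$, the longitudes of the $C_i$ and the meridian of $K$. Hence it preserves rigidity.

\begin{theorem}\label{thm:visible}
If $\Delta$ is a rigid system for $K$, then for all large $N$ the knot $K(N)$ is prime and every minimal diagram of $K(N)$ displays $\Delta$.
\end{theorem}

\begin{lemma}\label{lem:few}
For each $N$ in an infinite set of positive integers, let $D_N$ be a minimal diagram of $K(N)$. After passing to a subsequence, there is a fixed knot diagram displaying a system $\Delta'$ such that $D_N$ is obtained from it by inserting $\sigma^{2n_j(N)}$ at each disk $\Delta'_j$. Moreover, $n_j(N)\to\infty$ for every $j$.
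\end{lemma}

\begin{proof}
All bounds below are independent of $N$. Since $\sigma(\delta-e)=A(\delta-e)$ and $\sigma e=-A^{-3}e$, we have $\delta\sigma^{2N}=A^{2N}(\delta-e)+A^{-6N}e$. Therefore
\[
\delta^k f(K(N))=\sum_{r=0}^k A^{-4kN-8rN}g_r,
\]
where the Laurent polynomials $g_r$ do not depend on $N$. Up to a unit, $g_k$ is the bracket of a link diagram, so it is not zero. The lowest degree of $f(K(N))$ is thus $-12kN+O(1)$, and Lemma \ref{lem:bracket} gives
\[
3\wri(D_N)+|D_N|+2s(D_N)\geq 12kN-O(1).
\]
Let $\Gamma$ be the connected graph with a vertex for each of the $s(D_N)$ state circles and an edge for each crossing. We have
\[
|D_N|\leq 2kN+O(1),\qquad \wri(D_N)\leq|D_N|,\qquad s(D_N)\leq |D_N|+1.
\]
So each of these three inequalities is an equality up to $O(1)$. It follows that $|D_N|\to\infty$, that $D_N$ has boundedly many negative crossings, and that $\Gamma$ has bounded first Betti number.

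A separating edge of $\Gamma$ would be a nugatory crossing, and a minimal diagram has none. Hence every vertex has valence at least two, and $\Gamma$ is a union of boundedly many paths whose interior vertices have valence two. At such a vertex both crossings lie on the same side of the state circle, since otherwise both edges would separate. The other side of the circle is then a bigon face of $D_N$. So each path is a twist region.

The crossings in a twist region have a common sign, so all sufficiently long regions are positive. At a positive crossing the $A^{-1}$-smoothing does not respect orientations. Therefore each long region is a positive power of $\sigma$. Removing full twists from these regions reduces every $D_N$ to one of finitely many diagrams with marked disks. Pass to a subsequence on which the marked diagram is fixed and each number of removed twists is constant or tends to infinity. Finally, absorb the constant twists into the diagram.
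\end{proof}

\begin{lemma}\label{lem:pieces}
Let $\Delta'$ be a system for a knot $K'$, and let $X'$ be the exterior of $K'\cup C'$. Suppose no annulus in $X'$ joins longitudes of two different circles $C'_j$. If all $n_j$ are large, the hyperbolic JSJ pieces of the exterior of $K'(n_1,n_2,\dots)$ are exactly the filled hyperbolic pieces of $X'$.
\end{lemma}

\begin{proof}
Hyperbolic pieces remain hyperbolic by Theorem \ref{thm:filling}. Let $Y$ be a Seifert fibered piece. For large $n_j$ no filling slope is a fiber, so the fibration extends over the filling. It suffices to show that the filled piece is not a solid torus, because then all JSJ tori of $X'$ remain incompressible.

Suppose it is a solid torus. Its base is then a disk with at most one cone point. The piece $Y$ is neither a solid torus nor $T^2\times I$, so it has at least two exceptional fibers and filled tori in total. Hence the core of some filled torus, say $C'_1$, is a regular fiber. As $n_1$ is large, the fiber slope on that torus is the longitude.

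If a second circle $C'_j$ lay on $Y$, a vertical annulus would join it to the longitude of $C'_1$. Since $\lk(C'_1,C'_j)=0$, the other end of the annulus would also be a longitude, contrary to hypothesis. So $Y$ is fibered over an annulus with one exceptional fiber. Filling $Y$ along the fiber slope at $C'_1$ then produces a non-trivial lens space summand. This is impossible, because $0$-surgery on the unknot $C'_1$ is $S^1\times S^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:visible}]
Let $Z$ be the piece of $X$ containing $\partial X$. For large $N$ it fills to a hyperbolic JSJ piece $Z_N$ of the exterior of $K(N)$. As $Z_N$ contains the boundary of that exterior, $K(N)$ is prime.

Suppose that for infinitely many $N$ some minimal diagram $D_N$ fails to display $\Delta$. Apply Lemma \ref{lem:few}. If an annulus in $X'$ joins longitudes of $C'_i$ and $C'_j$, twisting along it replaces $(n_i,n_j)$ by $(n_i+n_j,0)$. This changes neither the filled manifold nor the cores, so we may then discard $C'_j$. After finitely many such steps Lemma \ref{lem:pieces} applies.

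Thus $Z_N$ is also a filling of a hyperbolic piece of $X'$. By Theorem \ref{thm:filling} applied to $Z$, the circles $C_i$ are geodesics in $Z_N$ with lengths tending to zero. By the same theorem applied to the pieces of $X'$, for large $N$ they are among the cores $C'_j$. So there is an ambient isotopy that takes $K(N)$ to the knot drawn by $D_N$ and takes the $C_i$ to distinct circles $C'_j$. By rigidity it can be continued so as to take each $\Delta_i$ to the corresponding $\Delta'_j$. Then $D_N$ displays $\Delta$, a contradiction.
\end{proof}

\section{Constructing the example}\label{sec:construction}

Fix $m\geq1$. We use coordinates $(x,y,z)$, call $z$ the height, and draw diagrams by forgetting $z$. A bar denotes the reflection $y\mapsto -y$. Informally, we lay down a heavy sheet of chain mail that can be crossed cheaply only along a prescribed network. A light curve then travels over the sheet.

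\medskip
\noindent{\bf The network.} In the plane take the points
\[
q=(0,1),\quad p=(1,1),\quad a=(1,3),\quad o=(2,2),
\]
\[
b=(3,0),\quad b'=(5,0),\quad d=(6,2).
\]
Let $R$ be the plane graph in Figure \ref{fig:R}. Its edges are the segments $qp$, $pa$, $ao$, $po$, $ob$, $od$, $db'$, their reflections, and $q\bar q$, $p\bar p$, $d\bar d$. Assign lengths $\lambda(pa)=\lambda(ao)=2$ and $\lambda(po)=3$, and the same lengths to the reflections of these edges. All other edges have length $1$. The three paths
\[
\rho_1=a\,p\,\bar p\,\bar a,\qquad \rho_2=d\,\bar d,\qquad \rho_3=q\,\bar q
\]
are called {\em roads}. Each is a segment parallel to the $y$-axis.

\begin{figure}[h]
\centering
\begin{tikzpicture}[scale=.8]
\foreach \s in {1,-1}{
\draw (0,\s)--(1,\s);
\draw (1,3*\s)--(2,2*\s)--(1,\s);
\draw (3,0)--(2,2*\s)--(6,2*\s)--(5,0);
\node at (.75,2.1*\s) {\scriptsize $2$};
\node at (1.7,2.7*\s) {\scriptsize $2$};
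\node at (1.7,1.35*\s) {\scriptsize $3$};}
\draw[ultra thick] (0,-1)--(0,1);
\draw[ultra thick] (1,-3)--(1,3);
\draw[ultra thick] (6,-2)--(6,2);
\draw[dotted] (3,0)--(5,0);
\node[above] at (0,1) {$q$};
\node[below right] at (1,1) {$p$};
\node[above] at (1,3) {$a$};
\node[above right] at (2,2) {$o$};
\node[left] at (3,0) {$b$};
\node[right] at (5,0) {$b'$};
\node[above] at (6,2) {$d$};
\node[left] at (0,0) {$\rho_3$};
\node[right] at (1,0) {$\rho_1$};
\node[right] at (6,0) {$\rho_2$};
\end{tikzpicture}
\caption{The graph $R$, with its roads in bold. Unlabeled edges have length $1$. The dotted segment is not an edge.}\label{fig:R}
\end{figure}

Extend each road slightly at both ends. At each of the six ends attach a small triangle that surrounds the extension and meets $R$ only in that end vertex. Attach a seventh, curvilinear triangle that contains the open segment $bb'$ in its interior and meets $R$ only in two of its vertices, $b$ and $b'$. The seven triangles are disjoint.

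Take $m$ disjoint translates of this complex along the $x$-axis. Extend their union, without subdividing it, to a simplicial triangulation $\mathcal T$ of $S^2$. The dual graph $G$ of $\mathcal T$ is trivalent and $3$-connected.

Place the vertex of $G$ in each small triangle at the tip of the extension, and call it a {\em foot} of that road. Place the vertex in each seventh triangle at the midpoint of $bb'$, and call it a {\em base}. Draw $G$ so that the extensions and the segments $bb'$ meet it only at these vertices. An edge of $G$ is {\em short} if it is dual to an edge of a copy of $R$, and it then inherits the length of that edge.

\medskip
\noindent{\bf The curves.} We use four kinds of closed curves.

\begin{itemize}
\item For each vertex $v$ of $G$, take a small circle $V_v$ around $v$, at height near $0$.

\item For each edge $e$ of $G$, take a thin oval $E_e$ along $e$, at height near $0$. Its ends reach just inside the circles at the endpoints of $e$.

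\item For each road $\rho_j$, take a thin oval $U_j$ around the extended road. Its two straight sides are parallel to the $y$-axis and have height $j+\frac12$. Near the two feet it descends and reaches just inside the circles there.

\item For each copy of $R$, take a curve $\ell$ made of four horizontal arcs $\ell_1,\dots,\ell_4$, joined in this cyclic order by vertical segments. The arc $\ell_j$ has height $j$. The four arcs closely follow the paths
\[
d\,b'\,b\,o\,a,\qquad a\,o\,d,\qquad d\,o\,p\,q,\qquad q\,p\,o\,d.
\]
\end{itemize}

We position $\ell$ as follows. Each $\ell_j$ is monotone in $x$. It lies in $y>0$, except that $\ell_1$ runs along the segment $b'b$ itself, where it dips to height near $0$ at the base. Arcs that follow a common edge appear, in order of increasing $y$, as $\ell_1,\ell_2$ along $oa$, as $\ell_4,\ell_3,\ell_2$ along $od$, and as $\ell_4,\ell_3$ along $opq$. The four vertical segments pass through the ovals $U_1$, $U_2$, $U_3$, $U_2$ respectively. The last of them has a slightly larger $x$-coordinate than the second.

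The projection of $\ell$ has exactly two self-crossings. They are near $o$, where $\ell_1$ passes under $\ell_3$ and $\ell_4$, and they have opposite signs. If the other curves are ignored, a Reidemeister II move removes them.

\medskip
\noindent{\bf The link.} Put $u=35m$ and $M=(28m+1)u$. Orient the curves, with $\ell$ oriented as above. Replace each curve by a {\em family} of closely spaced concentric copies, of the following size.
\begin{center}
\begin{tabular}{c|ccccc}
curve & $V_v$ & $E_e$, $e$ not short & $E_e$, $e$ short & $U_j$ & $\ell$\\ \hline
size & $M^2$ & $M^2$ & $\lambda(e)M$ & $u$ & $1$
\end{tabular}
\end{center}
Wherever an oval or $\ell$ enters a circle $V_v$, each copy of the one crosses each copy of the other twice. Make both crossings positive, and call the two components {\em clasped}. All other crossings are determined by the heights. This defines a link $L$. For each clasped pair, place a twisting disk just after one of its two crossings. These disks form a system $\Delta$.

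\medskip
\noindent{\bf The knot.} The {\em clasp graph} has a vertex for each component of $L$ and an edge for each clasped pair. It is connected. Choose a spanning tree, with $t$ edges say, and insert $\sigma$ at the $t$ corresponding disks. Each insertion merges two components, so the result is a knot $K_0$.

Let $K=K_0(N)$, and let $L_N$ be obtained from $L$ by inserting $\sigma^{2N}$ at every disk. The construction supplies diagrams $D_K$ of $K$ and $D_L$ of $L_N$, with $|D_K|=|D_L|+t$. The integer $N$ will be taken large.

\section{Properties of $K$}\label{sec:properties}

We first record two calculations, and then show that $\Delta$ is rigid.

\begin{pro}\label{pro:walk}
Each road is the unique shortest path in $R$ between its ends. The lengths of the roads are $5$, $1$ and $1$.

Now identify $b$ with $b'$. A closed walk from $b$ that visits $\rho_1,\rho_2,\rho_3,\rho_2$ in this order has length at least $17$. If equality holds, then up to reflection the walk is
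\[
b\,o\,a\,o\,d\,o\,p\,q\,p\,o\,d\,b'
\]
and the four visits occur at $a,d,q,d$.
\end{pro}

\begin{proof}
Every path from $a$ to $\bar a$ other than $\rho_1$ has length at least $6$, and the other two roads are single edges of length $1$. The distances between consecutive members of the list $b,\rho_1,\rho_2,\rho_3,\rho_2,b$ are $3,3,5,5,1$. They are realized only by $boa$, $aod$, $dopq$, $qpod$, $db'$ and the reflections of these paths. Consecutive paths must share an endpoint, so either all five are reflected or none is.
\end{proof}

In a link diagram, the {\em excess} of two components $P,Q$ is the number of crossings between them minus $2|\lk(P,Q)|$. It is never negative. Put
\[
\Theta=m(28uM+34M+8u+2).
\]
Since $m(8u+2)<M$ and $34m+1\leq u$, we have
\begin{equation}\label{eq:budget}
\Theta<(28mu+34m+1)M\leq(28m+1)uM=M^2.
\end{equation}

\begin{pro}\label{pro:count}
$|D_L|=2\sum|\lk(P,Q)|+\Theta$, where the sum is over unordered pairs of components of $L_N$.
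\end{pro}

\begin{proof}
Clasped pairs have no excess. We count the remaining contributions for one copy of $R$. Each copy of $U_j$ passes four times over each edge oval on its road, which gives $4(5+1+1)uM$. The curve $\ell$ passes twice over each edge oval for every time it crosses that edge, which gives $2\cdot 17M$. It crosses a copy of $U_1$, $U_2$, $U_3$ respectively $6$, $4$, $2$ times, with linking numbers $\pm1$, $0$, $\pm1$. This gives $8u$. Finally, $\ell$ crosses itself twice.
\end{proof}

\begin{pro}\label{pro:clasp}
The link $L$ has the following properties.
\begin{enumerate}
\item Every component is unknotted.
\item Different disks of $\Delta$ meet different pairs of components.
\item The clasp graph remains connected when one or two vertices are deleted.
\item The two components meeting $\Delta_i$ form a closed $2$-braid with axis $C_i$ and page $\Delta_i$.
\end{enumerate}
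\end{pro}

\begin{proof}
Parts (1) and (2) hold by construction. For (3), clasps between two families involve all their members. Each $\ell$ is clasped with just one family, and every other family has at least three members. For (4), remove the self-crossings of $\ell$ if it belongs to the pair. The diagram of the pair is then the closure of $\sigma^2$.
\end{proof}

\begin{pro}\label{pro:rigid}
$\Delta$ is a rigid system for $K_0$.
\end{pro}

\begin{proof}
Let $X$ be the exterior of $K_0\cup C$. Recall that $K_0$ and $L$ agree outside small neighborhoods of the rungs.

\medskip
\noindent{\bf Claim 1:} A sphere that misses $C$ and meets $K_0$ in two points bounds a ball that meets $K_0\cup C$ in a single unknotted arc.

{\em Proof:} Choose a counterexample that meets $\Delta$ in as few curves as possible. Each of these curves has linking number $0$ or $\pm1$ with $K_0$, so it bounds a disk in $\Delta$ with at most one puncture. Surgery along an innermost such disk would give two spheres, one of them a counterexample with fewer curves. So the sphere misses $\Delta$, and it meets $L$ in two points of one component $P$. By Property \ref{pro:clasp}(3), all other components of $L$ lie on one side of it. Hence so do all the disks. The other side contains only an arc of $P$, which is unknotted because $P$ is. $\square$

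\medskip
\noindent{\bf Claim 2:} The JSJ tori of $X$ can be isotoped off $\Delta$.

{\em Proof:} Arrange that all curves of intersection are non-trivial both in the tori and in $\Delta\cap X$. Suppose a torus $T$ still meets $\Delta$. The curves of $T\cap\Delta$ are parallel in $T$. So either all are meridional, or all are parallel to circles of $C$.

In the first case, surger $T$ along an innermost once-punctured disk. Claim 1, applied to the resulting sphere, shows that $T$ is compressible or boundary parallel. This is a contradiction.

In the second case we may take the rungs, and hence $L$, to miss $T$. Suppose two consecutive curves on $T$ lie in different disks $\Delta_i$ and $\Delta_j$. The annulus between them, together with the subdisks they bound, is a sphere that meets $L$ exactly in the punctures of $\Delta_i$ and $\Delta_j$. Each component of $L$ meets a sphere an even number of times, so this contradicts Property \ref{pro:clasp}(2).

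Thus $T$ meets only one disk $\Delta_i$. The innermost curve bounds a meridian disk of a solid torus $H$ with $\partial H=T$. This solid torus contains $K_0$, $L$ and all the other disks. An unknotted component of $L$ meets the meridian disk once, so $H$ is unknotted. The complementary solid torus must contain $C_i$, since $T$ is incompressible in $X$. The outermost annulus of $\Delta_i$ shows that $C_i$ is parallel there to a meridian of $H$. So $C_i$ is its core and $T$ is boundary parallel, again a contradiction. $\square$

\medskip
Since $K_0\cup\Delta$ is connected, one JSJ piece $Z$ contains $\partial X$ and $\Delta\cap X$. If $Z$ were Seifert fibered, the incompressible pair of pants $\Delta_1\cap X$ would be horizontal. It would then meet the torus around $C_2$, which it does not. So $Z$ is hyperbolic.

Let $\Delta'$ be another system with boundary $C$, isotoped to meet the JSJ tori minimally. A curve of intersection would be boundary parallel in $\Delta'\cap X$. An outermost one would cut off an incompressible annulus in $Z$ between two different boundary tori. No such annulus exists, so $\Delta'\cap X\subset Z$.

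The two systems have the same boundary slopes. Make their boundaries disjoint in $\partial X$, and minimize their intersection. Any remaining curve cuts off an annulus from each system. Choose one whose annulus in $\Delta$ is outermost. The union of the two annuli is boundary parallel in $Z$, and an isotopy across the parallelism reduces the intersection. Hence the two systems are disjoint in $X$.

The sphere $\Delta_i\cup\Delta_i'$ meets $L$ in four points. By parity, all four lie on the components $P,Q$ that meet $\Delta_i$. By Property \ref{pro:clasp}(2) and (3), the sphere bounds a ball $B_i$ that misses all other components of $L$ and all other disks.

By Property \ref{pro:clasp}(4), the exterior of $P\cup Q\cup C_i$ cut along $\Delta_i$ is a product. The incompressible pair of pants given by $\Delta'_i$ is isotopic to a level of this product \cite[Section 3]{Wa}. So $B_i$ meets $L$, and hence $K_0$, in a braid. The balls $B_i$ are disjoint, and an isotopy across them carries $\Delta'$ to $\Delta$.
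\end{proof}

\section{The crossing number of $K$}\label{sec:lower}

We now show that $D_K$ is minimal. Most of the work is done with the link.

\begin{theorem}\label{thm:link}
Let $D$ be a diagram of the union of $L_N$ and its rungs in which no rung takes part in a crossing. Then $|D|\geq|D_L|$.
\end{theorem}

\begin{proof}
Suppose $|D|<|D_L|$. Select one component from each family, and give it a weight equal to the size of its family. For each pair of selected components, multiply the excess by the two weights. The {\em cost} of the selection is the sum of these products plus the number of self-crossings of the curves $\ell$.

The average cost over all selections is at most $|D|-2\sum|\lk(P,Q)|$. By Property \ref{pro:count}, some selection has cost less than $\Theta$. Fix it. From now on $V_v$, $E_e$, $U_j$ and $\ell$ denote the selected components, or their projections in $D$.

By inequality \eqref{eq:budget}, a pair whose weights have product at least $M^2$ has no excess. If its linking number is zero, its projections are therefore disjoint. In particular:
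\begin{itemize}
\item each $V_v$ meets exactly those selected curves with which it is clasped;
\item the curves $E_e$ are pairwise disjoint;
\item if $e$ is not short, then $E_e$ meets no $U_j$ and no $\ell$.
\end{itemize}

For each edge $e=vv'$, the closed curve $E_e$ contains two non-overlapping subarcs from $V_v$ to $V_{v'}$ whose interiors miss both. For $i=1,2$, take an embedded arc with the same endpoints in the image of the $i$-th subarc. Then join the three endpoints on each $V_v$ by a minimal tree in $V_v$. As $G$ is trivalent, the result is an embedded copy $G_i$ of $G$.

By Theorem \ref{thm:whitney}, the faces of $G_i$ are disks that correspond to the vertices of $\mathcal T$, with their sides in the same cyclic order. We name the faces by these vertices. The connected set $V_v$ meets $G_i$ only in its tree, so it meets only the three faces at $v$. A subarc of $U_j$ or $\ell$ determines a walk among the faces. Each step either crosses the arc chosen in $E_e$ for a short edge $e$, or crosses the tree in a vertex circle with which that curve is clasped. We give steps of the first kind length $\lambda(e)$, and steps of the second kind length zero.

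\medskip
\noindent{\bf Claim 1:} Crossings between the curves $U_j$ and the curves $E_e$ cost exactly $28muM$. Each $U_j$ contains two subarcs whose walks in $G_1$ and $G_2$ are the road $\rho_j$. It crosses $E_e$ only if $e$ is dual to an edge of $\rho_j$. The curves $U_j$ are pairwise disjoint.

{\em Proof:} The curve $U_j$ contains two non-overlapping subarcs that join the circles at its feet and have interiors disjoint from all vertex circles. In each $G_i$, each subarc gives a walk in $R$ between the ends of $\rho_j$. These four walks use different crossings. By Property \ref{pro:walk}, the total cost over all roads is at least $4\cdot7m\cdot uM$. This cost is a multiple of $uM$, and by inequality \eqref{eq:budget} it is less than $(28m+1)uM$. So equality holds.

Hence all four walks are the road, and $U_j$ has no further crossings with edge ovals. Thus $U_j$ meets only the faces on its road and the faces at its two feet. These sets of faces are disjoint for different roads. $\square$

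\medskip
Fix one copy of $R$, with its base $\beta$ and its curves $\ell,U_1,U_2,U_3$. Let $z_0$ be the endpoint on $\ell$ of the rung between $\ell$ and $V_\beta$. It lies in a face at $\beta$.

\medskip
\noindent{\bf Claim 2:} Starting from $z_0$, the sequence of curves $U_j$ that $\ell$ passes under contains $U_1,U_2,U_3,U_2$ as a subsequence. The same holds for the curves that it passes over.

{\em Proof:} Each road together with its two small triangles is a contractible subcomplex of $\mathcal T$. These three subcomplexes are disjoint, so their complement is connected. Hence there is a path in $G$ from $\beta$ to a foot of $\rho_j$ that crosses none of the three roads and meets none of the other five feet.

Following this path along selected components and rungs gives an arc from $z_0$ to $U_j$. Use the arc to base a meridian $x_j$ of $U_j$ in $\pi_1(S^3-(U_1\cup U_2\cup U_3),z_0)$. By Claim 1, the arc crosses no $U_i$ with $i\neq j$ in $D$. The same is true in $D_L$.

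In either diagram the unknots $U_1,U_2,U_3$ have disjoint projections. So all Wirtinger generators belonging to $U_j$ are equal to one element $\xi_j$, and $\xi_1,\xi_2,\xi_3$ is a free basis. The element $x_j$ is conjugate to $\xi_j$ by a power of $\xi_j$, so $x_j=\xi_j$. In both diagrams, therefore, the undercrossings of $\ell$ spell its class in the basis $x_1,x_2,x_3$. In $D_L$ they spell the reduced word
\[
x_1^{\pm1}x_2^{\pm1}x_3^{\pm1}x_2^{\pm1}.
\]
The word read from $D$ reduces to this word, so it contains it as a subsequence.

For overcrossings, view the diagrams from below. In $D_L$ the arcs $\ell_3$ and $\ell_4$ each pass over both sides of $U_1$ near $p$, and the resulting letters cancel in pairs. The remaining word again has the displayed form. $\square$

\medskip
The walk of $\ell$ in $G_i$ stays among the vertices of this copy of $R$ and the third face at $\beta$. By Claims 1 and 2 it visits $\rho_1,\rho_2,\rho_3,\rho_2$ in order. By Property \ref{pro:walk} its length is at least $17$.

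Summing over $G_1$, $G_2$ and the $m$ copies of $R$, crossings between the curves $\ell$ and the curves $E_e$ cost at least $34mM$. This cost is a multiple of $M$, so Claim 1 and inequality \eqref{eq:budget} force equality. Up to reflection, the walk of $\ell$ in $G_1$ is therefore the one in Property \ref{pro:walk}, apart from steps of length zero at its ends. Moreover, $\ell$ crosses $U_1$ in the face $a$.

The sides of the face $o$ leading to $b,p,a,d$ occur in that cyclic order. One subarc of $\ell$ crosses this face between the sides $b$ and $a$, and two others cross it between the sides $p$ and $d$. So $\ell$ has at least two self-crossings.

The sides of the face $p$ leading to $o,a,q,\bar p$ occur in that cyclic order. Two subarcs of $\ell$ cross this face between $o$ and $q$, and two subarcs of $U_1$ cross it between $a$ and $\bar p$. With the crossing in the face $a$, this gives five crossings between $\ell$ and $U_1$. Two closed curves cross an even number of times, so there are at least six. The excess of this pair is thus at least $4$.

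By Claim 2, $\ell$ passes at least twice under $U_2$ and at least twice over it. So this pair also has excess at least $4$.

The cost of the selection is therefore at least
\[
28muM+34mM+m(8u+2)=\Theta,
\]
which contradicts its choice.
\end{proof}

\begin{cor}\label{cor:minimal}
For all large $N$, the knot $K$ is prime and $c(K)=|D_K|$.
\end{cor}

\begin{proof}
By Property \ref{pro:rigid} and Theorem \ref{thm:visible}, $K$ is prime and a minimal diagram of $K$ displays $\Delta$. Inserting $\sigma^{-1}$ at the $t$ disks of the spanning tree turns $K$ into $L_N$. In the diagram, each insertion cancels the adjacent positive crossing. We obtain a diagram of $L_N$ and its rungs with $c(K)-t$ crossings, none of them on a rung. Theorem \ref{thm:link} gives $c(K)\geq|D_L|+t=|D_K|$.
\end{proof}

\section{$c(S)<n^2c(K)$}\label{sec:final}

Take $N$ as in Corollary \ref{cor:minimal}. For each curve $\ell$, let $\alpha$ be the arc that runs from $b$ to $b'$ through the half-space $y>0$. It contains both self-crossings of $\ell$ and misses the twist regions, so it is also an arc of $K$.

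The graph $R$, its lengths and the straight sides of the ovals $U_j$ are symmetric. So the reflected arc $\bar\alpha$ crosses the rest of $D_K$ as many times as $\alpha$ does. It also has two self-crossings of opposite signs. The projections of $\alpha$ and $\bar\alpha$ meet only at their endpoints.

\begin{lemma}\label{lem:disk}
The curve $\alpha\cup\bar\alpha$ bounds an embedded disk $\Omega$ with $\Omega\cap K=\Omega\cap L_N=\alpha$. The $m$ disks are disjoint.
\end{lemma}

\begin{proof}
For a small $\epsilon>0$, the projection of $\alpha$ to the $xz$-plane is the polygonal arc with successive vertices
\begin{gather*}
(3,1),\ (1,1),\ (1,2),\ (6,2),\ (6,3),\\
(0,3),\ (0,4),\ (6+\epsilon,4),\ (6+\epsilon,1),\ (5,1).
\end{gather*}
This arc is embedded. Hence the segments joining the points of $\alpha$ to their reflections sweep out an embedded disk $\Omega$.

The vertex circles, the edge ovals and all twist regions are lower than $\Omega$. The straight sides of the ovals $U_j$ project to points of the $xz$-plane that are not on the arc. The ends of these ovals lie beyond $\Omega$ in the $y$-direction. The rest of $\ell$ projects into the region $3<x<5$, $z\leq1$, which also misses the arc. Finally, different copies of $R$ occupy disjoint ranges of $x$.
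\end{proof}

\begin{theorem}\label{thm:parallel}
There is a framing of $K$ such that, for every $n\geq2$, the link of $n$ parallel copies of $K$ has a diagram with $n^2c(K)-4m\lfloor n^2/4\rfloor$ crossings. Away from the arcs $\alpha$ and $\bar\alpha$, this diagram consists of $n$ strands running side by side along $D_K$.
\end{theorem}

\begin{proof}
Start with the thin blackboard band along $D_K$. Replace its part along each $\alpha$ by the disk $\Omega$, widened slightly in the $y$-direction. The knot runs along $b'b$ in the direction of decreasing $x$, so at both ends of $\alpha$ the right-hand edge of the band lies in $y>0$. The new band is therefore an embedded annulus $F$ with core $K$. Its right-hand boundary $K'$ follows the arcs $\alpha$, and its left-hand boundary $K''$ follows the arcs $\bar\alpha$.

We compare framings. Let $r$ be the sum of the signs of the crossings of $D_K$ that involve no arc $\alpha$. Let $h$ be the sum of the signs of the crossings between the arcs $\alpha$ and the rest of the diagram, and define $\bar h$ likewise using the arcs $\bar\alpha$. By Lemma \ref{lem:disk}, $\partial\Omega$ has linking number zero with every component of $L_N$ other than $\ell$. So $h=\bar h$. The self-crossings of each $\alpha$ and each $\bar\alpha$ cancel in sign, and hence
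\[
\wri(K')=\wri(K'')=r+h=\lk(K',K'').
\]
Thus the blackboard framings of $K'$ and $K''$ agree with the framing given by $F$.

Take $i=\lceil n/2\rceil$ blackboard parallels of $K'$ and $j=\lfloor n/2\rfloor$ blackboard parallels of $K''$. Since the framings agree, these are isotopic to $n$ parallel cores of $F$. The isotopy may be taken to fix a place where all $n$ strands run side by side.

A crossing of $D_K$ that involves no $\alpha$ gives $n^2$ crossings. A crossing of $\alpha$ with the rest of the diagram gives $in$ crossings, and its counterpart on $\bar\alpha$ gives $jn$, for a total of $n^2$. A self-crossing of $\alpha$ and its counterpart give only $i^2+j^2=n^2-2ij$. There are $2m$ crossings of the last kind, and $ij=\lfloor n^2/4\rfloor$. Since $|D_K|=c(K)$, the count follows.
\end{proof}

\medskip
{\em Proof of Theorem \ref{thm:cable}:} In the diagram of Theorem \ref{thm:parallel}, choose a place where the $n$ strands run side by side, and pass an outermost strand over the other $n-1$. This adds $n-1$ crossings and produces an $n$-strand cable of $K$, which proves the first inequality. The second holds because $4\lfloor n^2/4\rfloor\geq n^2-1>n-1$. By Corollary \ref{cor:minimal}, the knots given by different large values of $N$ are prime and have different crossing numbers.
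\qed

\medskip
{\em Proof of Corollary \ref{cor:FH}:} The cable in Theorem \ref{thm:cable} has winding number $n$. Divide the first inequality there by $n^2$ and let $n$ tend to infinity. This gives $ac(K)\leq c(K)-m$.
\qed

\medskip
{\em Proof of Theorem \ref{thm:pattern}:} Cut the pattern along a meridian disk that meets it in $n$ points, and fix a diagram of the resulting tangle. Choose $m$ larger than its number of crossings. Insert the tangle into the diagram of Theorem \ref{thm:parallel} where the strands run side by side. The result is a satellite of $K$ with the given pattern, drawn with fewer than $n^2c(K)$ crossings.
\qed

\end{document}
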